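\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\title{An All-Genus Formula at the Landau-Ginzburg Point of the $(3,3)$ Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Result}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

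\begin{abstract}
We compute, in every genus $g\geq 3$, the value at the Landau-Ginzburg point of the Gromov-Witten potential of the intersection of two cubics in $\bP^5$. The answer is a modular integral of the Noether-Lefschetz series of a pencil of cubic fourfolds, and its growth in $g$ counts the cubics in the pencil that contain a plane. The proof has two parts. In the first, localization on an auxiliary variety lets us compare the threefold with a K3 fibration far from the large volume limit. In the second, we evaluate the potentials of the K3 fibration as a theta lift at a CM point.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\bP^5$ be a smooth intersection of two cubics. The K\"ahler moduli space of this Calabi-Yau threefold has a Landau-Ginzburg point, where $X$ is replaced by the pencil of cubic polynomials that defines it. Let $\Theta_g$ be the constant term of the genus-$g$ Gromov-Witten potential of $X$ after continuation to that point. We determine these numbers.

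\begin{main}
For every $g\geq 3$,
\[
\Theta_g=\frac12\left(\frac{2\ri}{\Omega}\right)^{2g-2}\int^{\mathrm{reg}}\widehat K_g(\tau)\sum_{v\in\E^\vee}\varphi_v(\tau)\,v^{2g-2}\,\bar q^{\,|v|^2}\;\tau_2^{2g-3}\,d\tau_1d\tau_2,\qquad \Omega=\frac{3\,\Gamma(1/3)^6}{(2\pi)^4}.
\]
\end{main}

\noindent Here $\E^\vee$ is the dual of the $A_2$ lattice, $\varphi$ encodes the Noether-Lefschetz numbers of a pencil of cubic fourfolds, and $\widehat K_g$ comes from the Katz--Klemm--Vafa formula. All three are written out in Section \ref{sec:statements}.

\subsection{Context and motivation}

Huang--Klemm--Quackenbush \cite{HKQ} proposed to solve the higher-genus theory of a one-parameter Calabi-Yau threefold by combining the anomaly equations of \cite{BCOV} with conditions at the special points of its moduli space. Guo--Ross \cite{GR} proved their genus-one formula at the Landau-Ginzburg point of the quintic. The structural predictions for the quintic are now theorems in all genera. These include the Feynman rule of Chang--Guo--Li \cite{CGL1,CGL2}, the conifold gap of Chang--Guo--You--Zhang \cite{CGYZ}, and the Landau-Ginzburg/Calabi-Yau correspondence of Guo--Janda--Ruan \cite{GJR} (see also \cite{Fermat}).

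Such theorems do not evaluate the potentials at the Landau-Ginzburg point. They leave a polynomial undetermined in each genus, and the top coefficient of that polynomial shifts the value in question. Low-degree curve counts fix only the bottom coefficients. We know of no earlier formula for these values, valid in all genera, for a compact one-parameter threefold.

This paper gives such a formula for $X$. The genus-zero theory at the Landau-Ginzburg point of $X$ was identified with a hybrid model by Clader \cite{Clader}, and the genus-one potential was computed by Popa \cite{Popa}. In physics this point is called a K-point. Monnee--Weigand--Wiesner \cite{MWW}, who also use an extremal transition, and Aoufia--Maggiorotti--Wiesner \cite{AMW} argue that a heterotic string emerges there. In agreement with this, our formula has the shape of the heterotic one-loop integrals of \cite{AGNT,MM}. Douaud--Kashani-Poor \cite{DK} studied the large genus behavior near this point numerically. Corollary \ref{cor:growth} determines it at the point itself.

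\subsection{Precise statements of results}\label{sec:statements}

Consider a Calabi-Yau threefold with $h^{1,0}=0$, Euler number $\chi$, and Gromov-Witten potentials $F_g(t)$, $t\in H^2$, including the degree-zero terms. Let $V$ be its even cohomology with the usual symplectic form $S$, and let $P_\infty=H^4\oplus H^6$. On $V/P_\infty$ we use the linear coordinates $(x^0,x^0t)$ and set
\[
\F_g=(x^0)^{2-2g}F_g(t)+\delta_{g,1}\left(1-\tfrac{\chi}{24}\right)\log x^0 .
\]
The cone $\{x^0J(t)\}\subset V$ over the small J-function is the graph of $d\F_0$.

A \emph{polarization} is a Lagrangian subspace $P\subset V$. Wherever $P$ is transverse to the cone, the Fourier transform of $\exp\sum\hbar^{g-1}\F_g$ from $V/P_\infty$ to $V/P$, expanded by stationary phase, defines functions $\F_g^P$ on the cone \cite{Witten,ABK,CI}. In genus one only $d\F_1^P$ is defined. Explicitly, $\F^P_g$ is given by a \emph{Feynman rule}. It is a sum over stable graphs of genus $g$, with derivatives of the $\F_h$ at the vertices. The bivector on the edges is the difference between $P$ and $P_\infty$, viewed as complements of the tangent space of the cone.

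Write $[x]_m=\prod_{j=1}^m(x+jz)$, with the usual convention for $m<0$. We put $z=1$ except in Section \ref{sec:loc} and the appendix. The cone of $X$ is spanned by
\[
I_X(u)=\sum_{d\geq0}u^{d+H}\frac{[3H]_{3d}^2}{[H]_d^6}.
\]
At the Landau-Ginzburg point $u=\infty$ the Picard-Fuchs exponents are $\frac13,\frac13,\frac23,\frac23$. Fix a generic path from $0$ to $\infty$. Let $P_\LG$ be the polarization for which the periods $S(p,I_X)$, $p\in P_\LG$, are the solutions of exponent $\frac13$. We define
\[
\Theta_g:=\lim_{u\to\infty}u^{-(2g-2)/3}\,\F_g^{P_\LG}(I_X(u)).
\]
The existence of the continuation and of the limit is part of Theorem \ref{thm:comparison}. Throughout,
\[
(2\sin(\lambda/2))^{-2}=\sum_{g\geq0}\kappa_g\lambda^{2g-2},\qquad b_g=(2g-3)!\,\kappa_g=\frac{|B_{2g}|}{2g(2g-2)},\qquad \xi=\re^{2\pi\ri/3}.
\]

\subsubsection{Part one: comparison with a K3 fibration}

Let $Y'\subset\bP^2\times\bP^2\times\bP^1$ be a general intersection of divisors of degrees $(1,2,1)$ and $(2,1,1)$. It is fibered over $\bP^1$ in K3 surfaces, polarized by the lattice $\mathrm{NS}=\Z H_1\oplus\Z H_2$ with $H_i^2=2$ and $H_1H_2=5$. Let $\Lambda=\Z\oplus\mathrm{NS}\oplus\Z\,\pt$ be the Mukai lattice, with $(r,c,s)^2=c^2-2rs$.

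Restriction to a fiber, followed by division of $H^{2j}$ by $(2\pi\ri)^j$, maps the cone of $Y'$ to null vectors $\omega\in\Lambda_\bC$. Let $N$ be the cup product with the fiber class. Let $\cP$ be the variety of $N$-invariant polarizations whose image in $\Lambda_\bC=V/NV$ is a line $\ell(P)$. For $P\in\cP$, the potential $\F_g^P$ has a limit $\F_g^{P,\fib}(\omega)$ as the base $\bP^1$ becomes large.

\begin{theorem}[Comparison]\label{thm:comparison}
There are a polarization $P_0\in\cP$, a null vector $\omega_0$, and linear forms $x^1,x^2$ on $\Lambda_\bC$ vanishing at $\omega_0$ with the following property. For every $g\geq2$ the function
\[
\F_g^{P_0,\fib}-12\,b_g\left((x^1)^{2-2g}+(x^2)^{2-2g}\right)
\]
continues holomorphically to $\omega_0$, and its value there is $\Theta_g$.
\end{theorem}

\subsubsection{Part two: evaluation}

In Section \ref{sec:theta} we attach to $Y'$ a Borcherds lift $\Phi_g(\omega)$. We show that it is the value at $\ell=\bC\bar\omega$ of a function $\Phi_g^\ell(\omega)$ that is meromorphic in $\omega$ and rational in the null line $\ell$.

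\begin{theorem}[Fiber potentials]\label{thm:lift}
For $g\geq3$ and $P\in\cP$, we have $\F_g^{P,\fib}=\Phi_g^{\ell(P)}$.
\end{theorem}

The point $\omega_0$ is located by a genus-zero computation.

\begin{lemma}\label{lem:cm}
The real and imaginary parts of $\omega_0$ span a plane that meets $\Lambda$ in a lattice $A_2$. We have $\ell(P_0)=\bC\bar\omega_0$, and $\langle\alpha,\omega_0\rangle^6=\Omega^6$ for a root $\alpha\in A_2$.
\end{lemma}

Let $\tau=\tau_1+\ri\tau_2$, $q=\re^{2\pi\ri\tau}$, and $\Delta=\eta^{24}$. Define
\[
\sum_{g\geq0}K_g\lambda^{2g-2}=\frac1{(2\sin(\lambda/2))^2}\prod_{n\geq1}\frac{(1-q^n)^4}{(1-\re^{\ri\lambda}q^n)^2(1-\re^{-\ri\lambda}q^n)^2}.
\]
Multiplying this series by $\re^{-\lambda^2/4\pi\tau_2}$ defines the modular completions $\widehat K_g$, of weight $2g$. Let $\E=\Z[\xi]$ and $\E^\vee=\E/\sqrt{-3}$. For $v\in\E^\vee$, put $\vartheta_v=\sum_{w\in v+\E}q^{|w|^2}$ and $\partial\vartheta_v=(q\frac d{dq}-\frac{E_2}{12})\vartheta_v$, and set
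\begin{equation}\label{eq:phi}
\Delta\,\varphi_v=6E_4^2\,\partial\vartheta_v-\tfrac32E_4E_6\,\vartheta_v=
\begin{cases}-2+192q+196272q^2+\cdots& v\in\E,\\ 3402q^{4/3}+\cdots& v\notin\E.\end{cases}
\end{equation}
This is the Noether-Lefschetz series of a pencil of cubic fourfolds, computed by Li--Zhang \cite{LZ}. The pencil has $192$ singular members and $3402$ members that contain a plane. Finally, $\int^{\mathrm{reg}}$ denotes the limit as $T\to\infty$ of the integral over the part $\tau_2\leq T$ of the standard fundamental domain of $\mathrm{SL}_2(\Z)$.

\begin{theorem}[All-genus formula]\label{thm:main}
With these definitions, the formula in the Main Result holds for every $g\geq3$.
\end{theorem}

The sum over $v$ vanishes unless $g\equiv1\bmod3$. In the remaining genera the shortest vectors dominate.

\begin{corollary}[Large genus]\label{cor:growth}
As $g\to\infty$ with $g\equiv1\bmod 3$,
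\[
\Theta_g=3\cdot3402\cdot\frac{|B_{2g}|}{2g(2g-2)}\left(\frac{(2\pi)^3}{\sqrt3\,\Gamma(1/3)^6}\right)^{2g-2}\left(1+O(1/g)\right).
\]
\end{corollary}

\begin{remark}
We define $\Theta_g$ by analytic continuation, as in \cite{HKQ}. It is expected to agree, up to normalization, with the degree-zero invariant of the hybrid model of \cite{Clader}. We neither prove nor use that identification.
\end{remark}

\subsection{Plan of the paper}

Section \ref{sec:geometry} places $X$ and $Y'$ in one three-dimensional moduli space and states three propositions about it. They are proved in Sections \ref{sec:loc} to \ref{sec:flop}, and Theorem \ref{thm:comparison} is deduced at the end of Section \ref{sec:flop}. Section \ref{sec:theta} treats the theta lift. Section \ref{sec:comps} locates $\omega_0$ and finishes the remaining proofs. The appendix relates Givental's quantization to the Feynman rule.

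\subsection{Further directions}

The threefolds $X_{4,4}$ and $X_{6,6}$ also have K-points, and we expect similar formulas for them. We also expect the coefficients of $\varphi$ to be Donaldson-Thomas invariants of matrix factorizations, which would make Theorem \ref{thm:main} a Gopakumar-Vafa formula in a Landau-Ginzburg phase. Our method does not reach the quintic. Its Landau-Ginzburg point has finite monodromy, whereas we use the infinite monodromy at $u=\infty$ in an essential way.

\subsection*{Conventions}

We follow \cite{Giv2} for ancestor potentials and quantization, replacing $z$ by $-z$ where needed. Degrees of cohomology classes are complex degrees.

\section{Two planes and a flop}\label{sec:geometry}

\subsection{The threefolds}

Let $T$ be the blow-up of $\bP^5$ along two disjoint planes, with exceptional divisors $E_1,E_2$. It is a toric $\bP^1$-bundle over $\bP^2\times\bP^2$. Its nef cone is spanned by $H$ and the classes $H_i=H-E_i$. We have $-K_T=2D$, where $D=H+H_1+H_2$ is very ample.

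Let $Y=\{f_1=f_2=0\}\subset T$, for general sections $f_i$ of $\mathcal O(D)$. Its even cohomology is generated by $H,H_1,H_2$, and it has two small contractions that we need.

The image of $Y$ in $\bP^5$ is an intersection of two cubics containing both planes. It has $12$ nodes on each plane, where a $2\times3$ matrix of conics drops rank, and it smooths to $X$. Hence $\chi(Y)=\chi(X)+48=-96$. Let $\delta_1,\delta_2\in H^4(Y)$ be the classes of the exceptional curves.

Next, write $f_i=A_i\epsilon_2+B_i\epsilon_1$, where $\epsilon_j$ is the equation of $E_j$ and $A_i,B_i$ have bidegrees $(1,2),(2,1)$. The image of $Y$ in $\bP^2\times\bP^2$ is the hypersurface $A_1B_2=A_2B_1$, which has $33$ nodes. Its other determinantal resolution is $Y'$. So $Y'$ is a flop of $Y$, and its fiber class is $F=2H_1+2H_2-H$. Its fibers are the K3 surfaces classically attached to cubic fourfolds with two disjoint planes \cite{Hassett}.

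\subsection{The moduli space}

By \cite{Giv1}, the cones of $Y$ and $Y'$ are spanned by
\begin{align*}
I&=\sum_{d,e_1,e_2\geq0}y_0^{d+H}y_1^{e_1+H_1}y_2^{e_2+H_2}\frac{[D]^2_{d+e_1+e_2}}{[H_1]_{e_1}^3[H_2]_{e_2}^3[E_1]_{d-e_1}[E_2]_{d-e_2}},\\
I'&=\sum_{e_1,e_2,n\geq0}{y_1'}^{e_1+H_1}{y_2'}^{e_2+H_2}{y_3'}^{n+F}\frac{[H_1+2H_2+F]_{e_1+2e_2+n}[2H_1+H_2+F]_{2e_1+e_2+n}}{[H_1]_{e_1}^3[H_2]_{e_2}^3[F]_n^2}.
\end{align*}
The series $I$ solves the GKZ system with charges $H_1,H_2$ (three times each), $E_1$, $E_2$, and $-D$ (twice). It therefore continues along every path in the complement $\mathcal T\subset(\bC^*)^3$ of the principal $A$-determinant \cite{GKZ1}. In the toric variety of the secondary fan, the closure of that hypersurface contains no torus-fixed point \cite[Ch.~10]{GKZ2}. We use four fixed points:
\[
\begin{array}{lll}
\text{point}&\text{chamber}&\text{local coordinates}\\ \hline
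p_Y&H,\ H_1,\ H_2& y_0,\ y_1,\ y_2\\
p_X&H,\ E_1,\ E_2& u=y_0y_1y_2,\ \ 1/y_1,\ \ 1/y_2\\
p_\LG&-D,\ E_1,\ E_2&\psi=u^{-1/3},\ \ w_i=1/(\psi y_i)\quad(\text{on a triple cover})\\
p_{Y'}&H_1,\ H_2,\ -D\quad& y_1'=-y_1/y_0,\ \ y_2'=-y_2/y_0,\ \ y_3'=1/y_0.
\end{array}
\]
The boundary curve $\Gamma=\{y_1=y_2=\infty\}$ joins $p_X$ to $p_\LG$. We have
\begin{equation}\label{eq:coords}
y_1'=-1/(w_1^2w_2),\qquad y_2'=-1/(w_1w_2^2),\qquad y_3'=\psi/(w_1w_2).
\end{equation}
So the boundary surface $\Sigma=\{y_3'=0\}$ contains both $p_{Y'}$ and $p_\LG$, and near $p_\LG$ it is $\{\psi=0\}$.

We often \emph{propagate} a statement along a generic path in a boundary stratum, in the following sense. Suppose that a function is holomorphic near the path, away from the boundary. Its Laurent coefficients in the normal coordinates are then holomorphic along the path. Hence a formula for these coefficients, or their vanishing, persists along the whole path.

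\subsection{Outline of the proof of Theorem \ref{thm:comparison}}

Call a polarization $P$ \emph{regular} at a point $y$ of the universal cover of $\mathcal T$ if $(c,y)\mapsto cI(y)\bmod P$ is a local isomorphism there.

\begin{proposition}\label{prop:cont}
The monodromy of $I$ lies in $\mathrm{Sp}(V)$. The potentials $\F_g^P(I(y))$, $g\geq 2$, and $d\F^P_1$ of $Y$ converge near $p_Y$ and extend holomorphically to all regular pairs $(y,P)$. They are unchanged when a deck transformation is applied to $y$ and its monodromy to $P$.
\end{proposition}

Write $t=t_0H+t_1H_1+t_2H_2$ and $x^i=x^0t_i$ for $i=1,2$, so that $x^i=\pm S(\delta_i,I)$. Let $\delta$ be the span of $\delta_1$ and $\delta_2$.

\begin{proposition}\label{prop:con}
Along a generic path in $\Gamma$ starting near $p_X$, the following hold.
\begin{enumerate}
\item We have $x^i=-1/y_i+O(y_i^{-2})$. The monodromy around $y_i=\infty$ is a nontrivial transvection along $\delta_i$.
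\item The periods $S(p,I)$, $p\in\delta^\perp$, are holomorphic near $\Gamma$. They restrict to the periods of $I_X(u)$ under a symplectic isomorphism $\delta^\perp/\delta\cong H^{\mathrm{ev}}(X)$.
\item If $P\supset\delta$ and $g\geq2$, then $G_g^P:=\F_g^P-12b_g((x^1)^{2-2g}+(x^2)^{2-2g})$ is holomorphic near $\Gamma$. It restricts to the potential $\F_g^{P/\delta}(I_X(u))$ of $X$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:flop}
Continuation along $\{y_1=y_2=0\}$ takes $I$ to $-y_3'I'$, and the potentials of $Y$ to those of $Y'$, under a symplectic isomorphism preserving $P_\infty$. Along a generic path in $\Sigma$, the vector $\re^{-N\log y_3'}I'$ and the functions $\F_g^P(I')$, $P\in\cP$, extend holomorphically across $\Sigma$. The restriction $\F_g^{P,\fib}$ is rational in $P$.
\end{proposition}

Thus $X$ lives on $\Gamma$, and the fibers of $Y'$ live on $\Sigma$. We obtain Theorem \ref{thm:comparison} by comparing the two at the common point $p_\LG$.

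\section{Proof of Proposition \ref{prop:cont}}\label{sec:loc}

We realize $Y$ as a torus-fixed component of a variety whose invariants are polynomial in the Novikov variables. This strategy, including the use of roots of unity as weights, comes from the work of Chang--Guo--Li on mixed-spin-P fields \cite{CGL1}. In our situation an ordinary smooth variety suffices.

\subsection{The auxiliary variety}

Let $\mathbb B\to T$ be the toric $\bP^3$-bundle whose homogeneous coordinates $s_0,\dots,s_3$ have classes $L-D,L,L,L$. With coordinates $m_{ib}$ on $\bC^6$, set
\[
M=\Big\{s_0f_i=\sum_{b=1}^3m_{ib}s_b,\quad i=1,2\Big\}\subset\mathbb B\times\bC^6.
\]
Then $M$ is smooth, and it is proper over $\bC^6$. The class $c_1(M)=D+2L$ is ample.

Let $(\bC^*)^3$ act with weight $\varepsilon_b$ on $s_b$ and $-\varepsilon_b$ on $m_{ib}$. The fixed locus consists of $Y$ and three copies $T_1,T_2,T_3$ of $T$. The one-dimensional orbits with compact closure form a copy of $Y$ between $Y$ and each $T_b$, and a copy of $T$ between any two $T_b$. We specialize $\varepsilon_b=\xi^b$. No three of the points $0,\xi,\xi^2,1$ are collinear, so no denominator in the localization formula vanishes. Let $H_M$ be the specialized equivariant cohomology.

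Take $y_0/a,\ y_1/a,\ y_2/a,\ a$ as the Novikov variables for $H,H_1,H_2,L$. Put $\theta_j=y_j\partial_{y_j}$ and $\theta_D=\theta_0+\theta_1+\theta_2$. For any target, let $\mathsf S^*$ be the adjoint fundamental solution, so that $\mathsf S^*1=J$.

\begin{lemma}\label{lem:poly}
Every ancestor correlator of $M$ is a polynomial in the Novikov variables. For every even class $\gamma$ we have $\mathsf S^*_M\gamma=\mathcal D_\gamma J_M$, where $\mathcal D_\gamma$ is a polynomial in $z$, $y_j$, $a^{\pm1}$, $z\theta_j$, and $za\partial_a$.
\end{lemma}

\begin{proof}
Work before specializing. An invariant of class $\beta$ can be computed by first pushing forward to $\bC^6$. The result is a polynomial in the $\varepsilon_b$, and its degree is negative when $c_1\cdot\beta$ is large. This proves the first claim.

The variety $M$ retracts onto its fiber over $0$. That fiber is the union of $T\times\bP^2$ and a vector bundle over $Y$ with Thom class $\prod_b(L+\varepsilon_b)$. So divisors generate the even equivariant cohomology. The Novikov variables have positive degree, and the second claim follows from the graded Nakayama lemma.
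\end{proof}

\subsection{Localization}

The normal bundle of $Y$ is the sum of three copies of $\mathcal O(D)$, of weights $\varepsilon_b$, and six trivial line bundles. The quantum Riemann-Roch operator of \cite{CG} that removes the twist by this bundle is multiplication by $\sigma(z)\mathsf G(D)$. Here $\sigma=1+O(z)$ is a scalar, and $\mathsf G$ is given by Stirling's series:
\[
\log\mathsf G(x)=-\sum_b\Big(\frac{(\varepsilon_b+x)\log(1+x/\varepsilon_b)-x}{z}+\frac12\log(1+x/\varepsilon_b)+\sum_{m\geq1}\frac{B_{2m}\,z^{2m-1}}{2m(2m-1)(\varepsilon_b+x)^{2m-1}}\Big).
\]
Since $\varepsilon_1\varepsilon_2\varepsilon_3=1$, it satisfies $\mathsf G(x+mz)=\mathsf G(x)/\prod_b[x+\varepsilon_b]_m$.

\begin{theorem}[{\cite{Giv2}, \cite[\S2.2, \S3]{CGT}, \cite{CG}}]\label{thm:loc}
There is a symplectic power series $R(z)$, mapping the cohomology of the fixed locus to $H_M$, such that up to a constant
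\[
\A_M=\widehat R\,(\A_Y\A_{T_1}\A_{T_2}\A_{T_3}).
\]
The factors are untwisted ancestor potentials at suitable base points. The base point $t$ of $\A_Y$ and the $Y$-component $\Psi$ of $R^{-1}$ are determined by
\begin{equation}\label{eq:Psi}
\sigma\,\mathsf G(D)\,(\mathsf S_M^*\gamma)|_Y=\mathsf S_Y^*(t)\,\Psi(z)\gamma,
\end{equation}
expanded at $z=0$.
\end{theorem}

The proof in \cite{CGT} is written for toric bundles. It uses only that a fixed stable map breaks into stable maps to fixed components and covers of orbits, with nonzero smoothing weights. The form of the edge factors plays no role, so the proof applies to $M$. From now on we set $\Psi=0$ on odd classes.

\subsection{The operator $\Psi$}

Near $p_Y$, let $V_j(y)\subset V$ be the span of the derivatives of $I$ of order at most $j$. Then $V_1$ is Lagrangian, $V_2=V_0^\perp$, and $V_3=V$. These relations define $V_\bullet$ wherever some polarization is regular, and $V_j$ still contains the derivatives of order $j$. Set
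\[
\cV=\sum_{j=0}^3z^jV_j[[z]]\subset V[[z]].
\]
If $t$ is the mirror map of $I$, then $z^{\deg}\mathsf S^*_Y(t)$ identifies $H^{\mathrm{ev}}(Y)[[z]]$ with $\cV$. Give $z$ degree one. The elements of total degree $j$ go to $z^jV_j$, and the Poincar\'e pairing becomes $\pm z^{-3}S$.

\begin{lemma}\label{lem:Psi}
The base point $t$ is the mirror map of $I$. As an element of $\cV$, we have $\Psi\gamma=\mathcal D_\gamma\,\mathcal G\,I$, where
\[
\mathcal G=\sigma(z)\sum_{l\geq0}\frac{(az)^l}{l!}\,(\theta_D+1)^2\cdots(\theta_D+l)^2\,\mathsf G\big(z(\theta_D+l)\big)\ \in\ 1+z\,\bC[a,\theta_D][[z]].
\]
\end{lemma}

\begin{proof}
The equivariant mirror theorem \cite{Giv1} applies to $M$. For a class $\beta$ on $T$ and an $L$-degree $n$, the coefficient of the I-function is that of the J-function of $T$, multiplied by
\[
\frac{[L]_n^2}{[L-D]_{n-D\cdot\beta}\prod_b[L+\varepsilon_b]_n}.
\]
The terms with $D\cdot\beta+2n=1$ are divisible by $L-D$. Hence there is no mirror map, and the I-function is $J_M$.

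On $Y$ we have $L=D$, so only $l=n-D\cdot\beta\geq0$ contributes. By the difference equation for $\mathsf G$, the left side of \eqref{eq:Psi} for $\gamma=1$ becomes $\mathcal GI$ after applying $z^{\deg}$.

Since $\sum\varepsilon_b^{-1}=\sum\varepsilon_b^{-2}=0$, the coefficient of $1/z$ in $\log\mathsf G$ is $O(x^4)$. So every monomial $z^m\theta_D^j$ in $\mathcal G$ has $j\leq m$ or $m\geq3$. Thus $\mathcal GI\in\cV$, which identifies the base point. Now apply $\mathcal D_\gamma$.
\end{proof}

Consider the projector $\Pi(z)=\Psi(-z)^*\Psi(z)$ on $H_M[[z]]$.

\begin{lemma}\label{lem:rational}
The pairing under $S$ of any two derivatives of $I$ is a rational function of $y$. Consequently, the monodromy of $I$ lies in $\mathrm{Sp}(V)$.
\end{lemma}

\begin{proof}
We work with even classes. The projector $\Pi$ commutes with the quantum connection, in particular with $za\partial_a+z\theta_D+L\star$. The operator $za\partial_a+z\theta_D$ is nilpotent on $\cV/z\cV$. On the other blocks $L\star$ is invertible, because $L|_{T_b}=-\varepsilon_b$. So $\Pi(0)$ is a spectral projector of a polynomial matrix, for the eigenvalue zero, and it is rational in $(y,a)$. The higher coefficients of $\Pi$ are rational by induction. Their off-diagonal blocks are determined by the commutation relation, and their diagonal blocks by $\Pi^2=\Pi$.

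For a multi-index $\nu$, apply the corresponding $|\nu|$ operators of the quantum connection to $1$, and call the result $\gamma_\nu$. It is polynomial, and $\Psi\gamma_\nu=z^{|\nu|}(\theta^\nu I+O(z))$. Therefore
\[
\big(\gamma_\nu(-z),\Pi(z)\gamma_{\nu'}(z)\big)=\pm z^{|\nu|+|\nu'|-3}\big(S(\theta^\nu I,\theta^{\nu'}I)+O(z)\big),
\]
which proves rationality. Choose eight derivatives that form a basis of $V$. They satisfy a first-order system with rational coefficients and have a rational Gram matrix. The second claim follows.
\end{proof}

\subsection{Conclusion of Proposition \ref{prop:cont}}

Let $(y,P)$ be regular, and choose a line $W\subset P$ not contained in $V_2$. The flag $W\subset P\subset W^\perp$ is opposite to $V_\bullet$, so it identifies $\cV$ with $(\mathrm{gr}\,V)[[z]]$. Let $\Psi_P$ be the map $\gamma\mapsto\mathcal D_\gamma\mathcal GI$ in this trivialization. Its coefficients are holomorphic in $(y,P,W)$ and polynomial in $a^{\pm1}$. Near $p_Y$ we have $\Psi_P=A\Psi$, where $A=1+O(z)$ is symplectic and preserves total degree.

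Put $\Pi_0=\Pi(0)$. Kato's formula
\[
U=\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}
\]
gives a symplectic series with $U\Pi_0U^{-1}=\Pi$. Define
\[
E(z)=\Psi_P(0)^*\Psi_P(z)+(1-\Pi_0)U(z)^{-1}\in 1+z\,\mathrm{End}(H_M)[[z]].
\]
This series is symplectic, and its coefficients are polynomials in those of $\Psi_P$ and its adjoint. Each Taylor coefficient of $\log\widehat E\A_M$, in a fixed genus and at the point $-zE(z)1$, is a finite graph sum. By Lemma \ref{lem:poly}, it is holomorphic on the whole set of triples $(y,P,W)$.

We now evaluate these coefficients near $p_Y$. The product $ER$ is block diagonal, and it acts on $H^{\mathrm{ev}}(Y)$ by $A$. So the factor of $\widehat E\A_M$ belonging to $Y$ is $\widehat B\widehat A\A_Y$, where $B$ acts on $H^3(Y)$ only.

For dimension reasons, $\widehat A\A_Y$ does not depend on the coordinates of degree greater than one, as long as the coordinate of degree zero vanishes. Hence $\widehat B$ acts trivially on that locus. Likewise, since $\Psi1=I+O(z)$, the point of expansion may be replaced by its part of degree one, which is $I(y)$.

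By Lemma \ref{lem:app}, the derivatives of $\log\widehat E\A_M$ in the directions of degree one are therefore those of $\sum\hbar^{g-1}\F_g^P$. The only exceptions are a quadratic term in genus zero and the logarithm of a linear form in genus one. For $g\geq2$, homogeneity recovers $\F_g^P$ from its derivatives.

For $P=P_\infty$ and $W=H^6$ this is an identity of formal series in $y$, and it proves convergence. For general $P$ it provides the continuation. The result does not depend on $W$ or $a$, by the identity theorem. The construction is invariant when an element of $\mathrm{Sp}(V)$ is applied to $I$, $P$ and $W$ together. With Lemma \ref{lem:rational}, this proves the last assertion. \qed

\section{Proof of Proposition \ref{prop:con}}

\subsection{The mirror map}

Put $Q_j=\re^{t_j}$. On $\{y_0=0\}$, the series $I$ gives
\[
x^0=1,\qquad Q_0/y_0=(1+y_1)(1+y_2),\qquad Q_i=y_i/(1+y_i).
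\]
We move to $p_X$ inside this surface, keeping $y_1$ and $y_2$ close to the positive axis.

Only the terms with $e_1,e_2\leq d$ contribute to $x^0$ and to $x^0(t_0+t_1+t_2)-x^0\log u$. So these are power series in $u,1/y_1,1/y_2$. On $\Gamma$ only the terms with $e_1=e_2=d$ survive, and they give the first two components of $I_X$.

The coefficient of $y_0^dy_2^{e_2}$ in $x^1$ vanishes for $e_2>d$. For $e_2\leq d$ it is a polynomial in $\theta_1$ applied to
\[
C_d(y_1)=\frac{\partial}{\partial\epsilon}\Big|_{\epsilon=0}\sum_{e\geq0}\frac{d!\;y_1^{e+\epsilon}}{\Gamma(1+e+\epsilon)\Gamma(1+d-e-\epsilon)}=-(1+y_1)^d\int_{y_1}^\infty\frac{ds}{s(1+s)^{d+1}}.
\]
To check the second equality, note that both sides solve $(1+y)C'-dC=1/y$, and both equal $\log y+\sum_{j=1}^d1/j+o(1)$ at $0$. The integral shows that $C_d=O(1/y_1)$. Since $y_0=u/(y_1y_2)$, we get $x^1=-1/y_1+O(y_1^{-2})$. The same holds for $x^2$. Thus $(Q_0,t_1,t_2)$ are coordinates at $p_X$.

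\subsection{The potentials}

By Li--Ruan \cite{LR}, for $d>0$ the coefficient of $Q_0^d$ in $F_g^Y$ is a Laurent polynomial in $Q_1,Q_2$. Its value at $Q_1=Q_2=1$ is the degree-$d$ invariant of $X$. By Proposition \ref{prop:cont} and propagation, the sum of these terms is holomorphic at $p_X$.

The rest of $F_g^Y$ consists of the degree-zero terms and of $12\kappa_g\sum_i\mathrm{Li}_{3-2g}(Q_i)$. For $g\geq2$ the degree-zero term is $-\frac\chi2\kappa_g\zeta(3-2g)$, and
\[
\mathrm{Li}_{3-2g}(\re^t)=(2g-3)!\,t^{2-2g}+\zeta(3-2g)+O(t).
\]
There are similar expansions for $g=0,1$. Hence, for small $u\neq0$, the singular part of $\F_g$ near $\Gamma$ is the sum over $i=1,2$ of
\begin{equation}\label{eq:sing}
-6(x^i)^2\log x^i\quad(g=0),\qquad-\log x^i\quad(g=1),\qquad12b_g(x^i)^{2-2g}\quad(g\geq2).
\end{equation}
Because $\chi(X)=\chi(Y)-48$, the regular part restricts on $x^1=x^2=0$ to the potential $\F_g$ of $X$. This holds up to a multiple of $(x^0)^2$ in genus zero and a constant in genus one. The case $g=0$ gives (2) and the rest of (1).

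Now let $P\supset\delta$. Since $\delta\subset P\cap P_\infty$, the bivector of the Feynman rule is annihilated by $dx^1$ and $dx^2$. It involves only derivatives of $\F_0$ at fixed $x^1,x^2$. So it is holomorphic wherever $P/\delta$ is transverse to the cone of $X$, and it restricts to the bivector for $P/\delta$. The terms \eqref{eq:sing} contribute only to the graph without edges. This proves (3) near $p_X$. All three statements propagate along $\Gamma$. \qed

\section{Proof of Proposition \ref{prop:flop}}\label{sec:flop}

\subsection{The flop}

By \cite{LR}, the invariants of $Y$ and $Y'$ agree in all classes that are not multiples of the flopping class. For each fixed nonzero degree against $(H_1,H_2)$, they form a Laurent polynomial in $Q_0$. The remaining terms agree after continuation in $Q_0$, up to a quadratic term in $\F_0$ and a constant in $\F_1$. Propagation along $\{y_1=y_2=0\}$ therefore identifies the cones and the potentials.

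On this curve, $I$ gives
\[
x^0=1/(1-y_0),\qquad Q_0=y_0,\qquad Q_i/y_i=(1-y_0)^{-3}.
\]
Using $H=2H_1+2H_2-F$, one finds the same leading terms for $-y_3'I'$. By the reflection formula for the Gamma function, $-y_3'I'$ solves the same GKZ system as $I$. That system determines a logarithmic power series in $y_1',y_2'$ from its leading term. So $I$ and $-y_3'I'$ agree modulo $P_\infty$. As both lie on the cone, they are equal.

The translation $t\mapsto t+sF$ acts on $V$ by $\re^{sN}$, which preserves $P_\infty$ and every $P\in\cP$. After applying $\re^{-N\log y_3'}$, the vector $I'$, the tangent space of the cone, and all vertices of the Feynman rule are holomorphic at $y_3'=0$.

The limiting tangent space has image $\omega^\perp$ in $\Lambda_\bC$, and it meets $NV$ in $\bC N\omega$. It is thus transverse to $P$ exactly when $\ell(P)\not\perp\omega$. In that case the bivector is holomorphic at $y_3'=0$ and rational in $P$. Propagating along $\Sigma$ finishes the proof. \qed

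\subsection{Conclusion of Theorem \ref{thm:comparison}}\label{sec:corner}

Let $\mathbb U$ be a small polydisc with coordinates $(\psi,w_1,w_2)$, and let $\mathbb U^\circ$ be the complement of the coordinate planes. We can continue $I$ to $\mathbb U^\circ$ along $\Gamma$ or along $\Sigma$. By Proposition \ref{prop:cont}, the two branches and their potentials differ by an element of $\mathrm{Sp}(V)$, which we use to identify them.

Let $\mu$ be the monodromy as $u^{-1}$ circles the origin with $y_1,y_2$ fixed. It fixes $\delta$. It acts on $\delta^\perp/\delta$ with two Jordan blocks of size two, with eigenvalues $\xi$ and $\xi^{-1}$. So $P_\LG$ lifts to a generalized eigenspace of $\mu$ inside $\delta^\perp$. Let $P_0$ be the sum of this space and $\delta$. It is a polarization, and it is invariant under the local monodromy group.

The periods of $P_0$ have a basis $x^1,x^2,x^3,x^4$, where $x^3$ is an eigenfunction of $\mu$ with $x^3|_\Gamma=\psi+O(\psi^4)$, and $x^4-x^3\log\psi$ is single-valued on $\mathbb U^\circ$. The monodromy around $\psi=0$ is $\re^{2\pi\ri N}$, and $\ker N=NV$. It follows that $P_0\in\cP$, and that $x^1,x^2,x^3$ are linear forms on $\Lambda_\bC$. Their common kernel is $\ell(P_0)$, and $x^3$ is the pairing with a generator of $\ell(P_0)$.

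Consider the functions
\[
x^1/\psi,\qquad x^2/\psi,\qquad x^3/\psi,\qquad (x^4-x^3\log\psi)/\psi.
\]
Their Laurent series on $\mathbb U^\circ$ contain no negative powers of $w_i$, by Proposition \ref{prop:con}, and none of $\psi$, by Proposition \ref{prop:flop}. So they are holomorphic on $\mathbb U$. Moreover, $x^i/\psi=-w_i+O(w_i^2)$ for $i=1,2$, and $x^3/\psi=1$ at the origin. Hence $x^1/x^3$, $x^2/x^3$ and $\exp(x^4/x^3)$ are coordinates on $\mathbb U$, after shrinking. In particular $P_0$ is regular on all of $\mathbb U^\circ$.

By Proposition \ref{prop:cont}, the function $\psi^{2g-2}G_g^{P_0}$ is now holomorphic and single-valued on $\mathbb U^\circ$. By Propositions \ref{prop:con} and \ref{prop:flop} again, it is holomorphic on $\mathbb U$. Restricting to $\Gamma$ shows that its value at the origin is $\Theta_g$.

It remains to restrict to $\Sigma$. Let $\omega(w)$ be the image of $I/\psi$ in $\Lambda_\bC$ at $\psi=0$. Three of its coordinates are holomorphic at $w=0$. So is the fourth, because $\omega(w)$ is null and $x^3(\omega(w))$ is a unit. Put $\omega_0=\omega(0)$. Then $w\mapsto\bC\omega(w)$ is a local isomorphism onto the quadric. By homogeneity, the restriction of $\psi^{2g-2}G_g^{P_0}$ to $\Sigma$ is the function in Theorem \ref{thm:comparison}, evaluated at $\omega(w)$. \qed

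\section{Fiber classes and the theta lift}\label{sec:theta}

\subsection{Noether-Lefschetz numbers}

The fibration $Y'\to\bP^1$ has Hodge degree $2$ and $48-\chi(Y')=144$ nodal fibers. Divide its Noether-Lefschetz series by $\Delta$. The result is a weakly holomorphic vector-valued modular form $(f_v)_{v\in\Lambda^\vee/\Lambda}$ of weight $-2$ for the Weil representation \cite{MP,KMPS}. The exponents of $f_v$ lie in $v^2/2+\Z$ and are at least $-1$. Also,
\[
f_0=(-2+144q+\cdots)/\Delta=-2q^{-1}+96+\cdots.
\]
Let $c(v)$ be the coefficient of $q^{v^2/2}$ in $f_v$. Let $\sum_{j=0}^gc_{g,j}(v)\tau_2^{-j}$ be the coefficient of $q^{v^2/2}$ in $\widehat K_gf_v$.

\begin{theorem}[\cite{MP,KMPS,PT}]\label{thm:kkv}
For $g\geq2$, and for $Z\in\mathrm{NS}_\bC$ with large ample imaginary part,
\[
\F_g^{P_\infty,\fib}(\re^Z)=\tfrac12c_{g,0}(0)\,\zeta(3-2g)+\sum_{\beta\in\mathrm{NS}^\vee,\ \beta\cdot(H_1+H_2)>0}c_{g,0}(\beta)\,\mathrm{Li}_{3-2g}(\re^{2\pi\ri\beta\cdot Z}).
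\]
\end{theorem}

The sum is the Gromov-Witten/Noether-Lefschetz correspondence combined with the Katz--Klemm--Vafa formula. The first term is the degree-zero term, since $c_{g,0}(0)=96\kappa_g=-\chi(Y')\kappa_g$.

\subsection{The lift}

Let $g\geq3$ and $k=2g-2$. For $\omega$ in the cone over the period domain of $\Lambda$, write $|\omega|^2=\langle\omega,\bar\omega\rangle$ and define
\begin{equation}\label{eq:lift}
\Phi_g(\omega)=\frac12\Big(\frac{2}{\ri|\omega|^2}\Big)^k\int^{\mathrm{reg}}\widehat K_g\sum_{v\in\Lambda^\vee}f_v\,\langle v,\bar\omega\rangle^k\,q^{-v^2/2}\,\re^{-4\pi\tau_2|\langle v,\omega\rangle|^2/|\omega|^2}\,\tau_2^{k-1}d\tau_1d\tau_2.
\end{equation}
By \cite[\S6]{Bor}, this function is real analytic away from the divisors $v^\perp$ with $-2\leq v^2<0$. It is invariant under the group $\mathrm O'$ of isometries that preserve the domain and act trivially on $\Lambda^\vee/\Lambda$. Integrating the term of a single vector $v$ over the whole strip $|\tau_1|\leq\frac12$ gives
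\begin{equation}\label{eq:single}
\Phi_{g,v}(\omega)=\frac1{2(2\pi\ri)^k}\sum_{j=0}^gc_{g,j}(v)\,\Gamma(k-j)\Big(\frac{4\pi\langle v,\bar\omega\rangle}{|\omega|^2}\Big)^j\langle v,\omega\rangle^{j-k}.
\end{equation}
This integral converges because $j\leq g<k$. That is where we need $g\geq3$.

\begin{lemma}\label{lem:cusp}
There is a unique function $\Phi_g^\ell(\omega)$ with $\Phi_g^{\bC\bar\omega}(\omega)=\Phi_g(\omega)$ that is meromorphic in $\omega$ and polynomial on the affine plane of null lines $\ell\not\perp\omega$. It is invariant under $\mathrm O'$, and $\Phi_g^{\bC\pt}=\F_g^{P_\infty,\fib}$.
\end{lemma}

The computation follows \cite[\S14]{Bor} and \cite{MM}.\footnote{Oberdieck--Williams \cite{OW} prove the analogous statement for input of depth at most $k/2$, and they state that this bound is necessary. Our input has depth $k/2+1$. The proof below shows that depth less than $k$ is enough here, so we give it rather than quote it.}

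\begin{proof}
Let $\omega=\re^Z$ and $r=\mathrm{Im}\,Z$, so that $|\omega|^2=2r^2$. The null lines not orthogonal to $\omega$ are spanned by the vectors $\re^Z(\nu^2/2,-\ri\nu,-1)$ with $\nu\in\mathrm{NS}_\bC$. The line $\bC\pt$ is $\nu=0$, and the line $\bC\bar\omega$ is $\nu=r/r^2$.

Take $r$ large and close in direction to $H_1+H_2$. The unfolding formula \cite[Theorem 7.1]{Bor} writes $\Phi_g$ as a sum of terms of three kinds.

First, each $\beta\neq0$ contributes the nonzero Fourier modes of $\sum_{n\in\Z}\Phi_{g,(0,\beta,n)}$, computed by Poisson summation. Put $x=\beta\cdot Z-n$. The $j$th term of \eqref{eq:single} is a multiple of
\[
\left(\nu^2x/2-\ri\beta\cdot\nu\right)^jx^{j-k}.
\]
Its polynomial part in $x$ has no nonzero modes. Its polar part gives polylogarithms in $\re^{\pm2\pi\ri\beta\cdot Z}$, with coefficients polynomial in $\nu$. At $\nu=0$ only $j=0$ survives, and we obtain the sum in Theorem \ref{thm:kkv}.

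Second, $\beta=0$ contributes the zeta-regularized sum $\sum_{n\neq0}\Phi_{g,(0,0,n)}$. It is a combination of the terms $\zeta(k-2j)(\nu^2)^j$. Its value at $\nu=0$ is $\frac12c_{g,0}(0)\zeta(1-k)$.

Third, the zero modes contribute $|r|^{1-k}$ times a theta lift for the Lorentzian lattice $\mathrm{NS}$, evaluated at $r/|r|$. By \cite[Theorem 10.3]{Bor}, on each Weyl chamber this lift is a polynomial of degree at most $2g-k+1=3$. So this contribution is
\[
(\nu^2)^{g-3}\left(C_3(\nu)+\sqrt{\nu^2}\,C_2(\nu)\right),
\]
with $C_m$ homogeneous of degree $m$.

By real analyticity, $\Phi_g$ minus the term containing $C_2$ is polynomial in $\nu$ on the whole domain, with holomorphic coefficients away from the singular divisors. If $C_2\neq0$, then the complexification of $\Phi_g$ in $\bar\omega$ is branched exactly along $\{\ell\perp\pt\}$. This is impossible, because $\mathrm O'$ moves $\bC\pt$. Hence $C_2=0$, and the third contribution is a polynomial that vanishes at $\nu=0$.

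The poles are of finite order by \eqref{eq:single}. Uniqueness holds because $\omega$ and $\bar\omega$ are independent variables, and it implies the invariance.
\end{proof}

\begin{lemma}\label{lem:special}
Let $\omega_0$ be any point of the domain. The difference
\[
\Phi_g^{\bC\bar\omega_0}(\omega)-\frac{b_g}2\sum_{0\neq v\perp\omega_0}c(v)\,(2\pi\ri\langle v,\omega\rangle)^{-k}
\]
is holomorphic at $\omega_0$. Its value there is the integral \eqref{eq:lift} at $\omega=\omega_0$.
\end{lemma}

\begin{proof}
Subtract from $\Phi_g$ the finitely many nonzero $\Phi_{g,v}$ with $0\neq v\perp\omega_0$. For each such $v$, what remains is an integral over a bounded region. It is real analytic, and it vanishes at $\omega_0$ because of the factor $\langle v,\bar\omega\rangle^k$. So the difference is real analytic at $\omega_0$ \cite[Theorem 6.2]{Bor}, with the stated value.

Now replace $\bar\omega$ by $\bar\omega_0$. In the subtracted terms only $j=0$ survives. Finally, $c_{g,0}(v)=\kappa_gc(v)$ when $v^2<0$.
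\end{proof}

\section{Genus-zero computations and conclusions}\label{sec:comps}

\subsection{Proof of Lemma \ref{lem:cm}}

We travel from $p_{Y'}$ to $p_\LG$ close to the diagonal $y_1'=y_2'=y$ of $\Sigma$. Put $h=H_1+H_2$, so that $h^2=14$. On the diagonal the image of $I'$ in $\Lambda_\bC$ has the form $\varpi\,\re^{\rho h}$, where
\[
\varpi=\sum_ns_ny^n,\qquad s_n=\sum_e\binom ne^2\binom{n+e}n\binom{2n-e}n .
\]
We use the classical identity
\[
\binom{n+j}n^2=\sum_e\binom ne^2\binom{2n+j-e}{2n},
\]
and the following case of Euler's transformation of ${}_2F_1$:
\[
\sum_j(-1)^{n-j}\binom{3n+1}{n-j}\binom{n+j}n\binom{2n+j-e}{2n}=\binom{n+e}n\binom{2n-e}n .
\]
Together they give $s_n=\sum_j(-1)^{n-j}\binom{3n+1}{n-j}\binom{n+j}n^3$. This is Cooper's sequence $1,4,48,\dots$ of level seven. By \cite[Theorem 3.1]{Cooper} (see also \cite{Zud}), it has the modular parametrization
\begin{equation}\label{eq:cooper}
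y=\frac{\eta(\rho)^4\eta(7\rho)^4}{\eta(\rho)^8+13\eta(\rho)^4\eta(7\rho)^4+49\eta(7\rho)^8},\qquad\varpi=\frac{7E_2(7\rho)-E_2(\rho)}6 .
\end{equation}
The modular variable here is indeed our $\rho$. The branches of $\varpi$ span the space of quadratic polynomials in the modular variable, multiplied by $\varpi$. They also lie in the span of $\varpi,\varpi\rho,\varpi\rho^2$. Both variables equal $\frac1{2\pi\ri}\log y+o(1)$, so they agree.

Comparing modular forms on $\Gamma_0(7)$ gives Ramanujan's identity $\varpi^3y^2=\eta(\rho)^6\eta(7\rho)^6$. The weight-two form $\varpi$ vanishes at the elliptic point
\[
\rho_0=\frac{5+\sqrt{-3}}{14},\qquad7\rho_0^2-5\rho_0+1=0,
\]
so $y=\infty$ there. We choose our path to end at $\rho_0$. By \eqref{eq:coords} we have $I/\psi=-y^{2/3}I'$ on the diagonal. Hence, up to a sixth root of unity,
\[
\omega_0=\eta(\rho_0)^2\eta(7\rho_0)^2\,\re^{\rho_0h},\qquad\re^{\rho_0h}=(1,0,-1)+\rho_0\,(0,h,5).
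\]
The two integral vectors on the right have squares $2$ and $14$ and product $-5$. They span an even lattice of determinant $3$, which is therefore a primitive copy of $A_2$.

Let $\alpha=(1,0,-1)$. We have $\rho_0=1/(2-\xi)$ and $7\rho_0=\xi+3$. Therefore
\[
\eta(\rho_0)^{12}\eta(7\rho_0)^{12}=(2-\xi)^6\Delta(\xi),\qquad\langle\alpha,\re^{\rho_0h}\rangle=2-5\rho_0=-\frac{\sqrt{-3}}{2-\xi}.
\]
The Chowla--Selberg formula gives $\Delta(\xi)=-27\,\Gamma(1/3)^{36}/(2\pi)^{24}$. Thus $\langle\alpha,\omega_0\rangle^6=-27\Delta(\xi)=\Omega^6$.

Finally, the loop defining $\mu$ circles $y=\infty$ once. By \eqref{eq:cooper}, $\mu$ acts on the span of $1,h,\pt$ as the symmetric square of an elliptic element of order three. Its eigenvalues on $\omega_0$ and $\bar\omega_0$ are the two primitive cube roots of unity. On the other hand, $\mu$ preserves $\ell(P_0)$ and fixes the forms $x^1$ and $x^2$, while $x^3(\omega_0)\neq0$. Hence $\ell(P_0)=\bC\bar\omega_0$. \qed

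\medskip

The last step also shows that $\mu$ rotates $A_2$ by $2\pi/3$ and fixes its orthogonal complement. This isometry is a product of two reflections in roots of $A_2$, so it lies in $\mathrm O'$.

\subsection{Conclusion of Theorem \ref{thm:lift}}

Let $\mathcal U\subset\Sigma$ be the union of small punctured neighborhoods of $p_{Y'}$ and $p_\LG$ and a thin tube around our path. On $\mathcal U$ the vector $\omega$ stays in the period domain. The monodromy of $\mathcal U$ acts on $\Lambda$ through $\mathrm O'$. Indeed, it is generated by the translations $\re^{H_i}$, by $\mu$, and by the transvections along $\delta_i\in NV$, which act trivially on $\Lambda$.

On the universal cover of $\mathcal U$, consider
\[
\F_g^{P,\fib}-\Phi_g^{\ell(P)}.
\]
It is rational in $P\in\cP$. By Lemma \ref{lem:cusp}, it vanishes identically for $P=P_\infty$. Both terms are equivariant under monodromy, so it vanishes on the whole orbit of $P_\infty$. It remains to see that this orbit is Zariski dense.

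The variety $\cP$ is an affine line bundle over the quadric of null lines. To see this, note that $P\cap NV$ is the annihilator of $\ell(P)$, and the only further choice is a lift of $\ell(P)$ modulo this space.

The vector $\mu(\pt)$ is null, lies in the span of $1,h,\pt$, and is not proportional to $\pt$. So its rank is nonzero, and its translates under $\mathrm{NS}$ are dense in the quadric. Over any $\ell$ with $x^1(\ell)\neq0$, the transvection along $\delta_1$ acts on the fiber of $\cP$ by a nonzero translation. Thus the orbit is dense. \qed

\subsection{Conclusion of Theorem \ref{thm:main}}

By Theorem \ref{thm:lift} and Lemma \ref{lem:cm}, we have $\F_g^{P_0,\fib}=\Phi_g^{\bC\bar\omega_0}$. We compare the polar parts in Theorem \ref{thm:comparison} and Lemma \ref{lem:special}. Both are homogeneous of degree $-k$ in $(x^1,x^2)$, and their difference is holomorphic. So they are equal:
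\[
\frac12\sum_{0\neq v\perp\omega_0}c(v)\,(2\pi\ri\langle v,\omega\rangle)^{-k}=12\left((x^1)^{-k}+(x^2)^{-k}\right).
\]
It follows that $\Theta_g$ is the integral \eqref{eq:lift} at $\omega_0$. Since the identity holds for all even $k\geq4$, it also gives
\begin{equation}\label{eq:48}
\sum_{0\neq v\perp\omega_0}c(v)=48 .
\end{equation}

Write $v=v_++v_-$, with $v_+\in A_2^\vee$ and $v_-\perp A_2$. The map $v\mapsto\langle v,\omega_0\rangle/\langle\alpha,\omega_0\rangle$ identifies $A_2^\vee$ with $\E^\vee$, and $v_+^2/2$ with $|v_+|^2$. For $w\in\E^\vee$, set
\[
\tilde\varphi_w=\sum_{v_+=w}f_v\,q^{-v_-^2/2}.
\]
We have $|\omega_0|=|\langle\alpha,\omega_0\rangle|$, so \eqref{eq:lift} becomes
\[
\Theta_g=\frac12\Big(\frac{2\ri}{\langle\alpha,\omega_0\rangle}\Big)^k\int^{\mathrm{reg}}\widehat K_g\sum_{w\in\E^\vee}\tilde\varphi_w\,\bar w^k\,\bar q^{\,|w|^2}\,\tau_2^{k-1}d\tau_1d\tau_2 .
\]
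The function $\tilde\varphi_w$ depends only on whether $w\in\E$. So we may replace $\bar w$ by $w$, and the sum vanishes unless $6\mid k$. By Lemma \ref{lem:cm}, we may then replace $\langle\alpha,\omega_0\rangle$ by $\Omega$.

It remains to show that $\tilde\varphi=\varphi$. The vector $\tilde\varphi$ is the contraction of $f$ with a binary theta series. So $\Delta\tilde\varphi$ is a holomorphic form of weight $11$ with the same multiplier as $\vartheta$. The Wronskian of the two distinct components of $\vartheta$ is $\eta^8$. By Cramer's rule, $\Delta\tilde\varphi$ is therefore a linear combination of $E_4E_6\vartheta$ and $E_4^2\partial\vartheta$. The components of these two forms at $w=0$ begin with $1-258q$ and $-\frac1{12}-\frac{65}2q$, so two coefficients determine the combination. By \eqref{eq:48},
\[
\tilde\varphi_0=-2q^{-1}+(96+48)+\cdots,\qquad\Delta\tilde\varphi_0=-2+192q+\cdots.
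\]
This agrees with \eqref{eq:phi}. \qed

\subsection{Proof of Corollary \ref{cor:growth}}

Split the integral at $\tau_2=30$. On the compact part we have $|\widehat K_g|\leq C^g$ and $\sum|v|^k|q|^{|v|^2}\leq C^gg!$. So that part is $O(C^gg!)$, which is negligible compared with $b_g$.

The remaining part of the integral is
\[
\sum_{v\neq0}v^k\int_{30}^\infty a_g(v,\tau_2)\,\re^{-4\pi\tau_2|v|^2}\tau_2^{k-1}d\tau_2,
\]
where $a_g(v,\tau_2)$ is the coefficient of $q^{|v|^2}$ in $\widehat K_g\varphi_v$. Cauchy's estimate on $|\lambda|=6$ and $|q|=\re^{-3\pi}$ gives $|a_g|\leq C\,6^{-k}\re^{3\pi|v|^2}$. Hence the vectors with $|v|\geq1$ contribute
\[
O\big(\Gamma(k)\,(6\cdot3.9\pi)^{-k}\big).
\]

The other six vectors have $|v|^2=1/3$ and $v^k=(-3)^{1-g}$. For them,
\[
a_g=3402\sum_{j=0}^g\frac{\kappa_{g-j}}{j!}\,(-4\pi\tau_2)^{-j}.
\]
Extending their integrals down to $\tau_2=0$ costs $O(C^g)$. They then contribute to $\Theta_g$ the amount
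\[
3\cdot3402\,\Big(\frac{\sqrt3}{2\pi\Omega}\Big)^k\sum_{j=0}^g\frac{(-1/3)^j}{j!}\,\kappa_{g-j}\,\Gamma(k-j).
\]
We have $\kappa_{g-j}/\kappa_g\leq C(2\pi)^{2j}$ and $\Gamma(k-j)/\Gamma(k)\leq(g-2)^{-j}$. So the last sum is $b_g(1+O(1/g))$. The longer vectors are exponentially smaller, because $8\pi^2/\sqrt3<6\cdot3.9\pi$. \qed

\appendix
\section{}

Here we derive the Feynman rule from Givental's quantization. For the quintic, a statement of this kind is proved in \cite{CGL2}.

Let $\A$ be the ancestor potential of a Calabi-Yau threefold at a point $t\in H^2$. Grade the loop space $\cH=\cH_+\oplus\cH_-$ by total degree, so that the symplectic form pairs $\cH^j$ with $\cH^{2-j}$. The fundamental solution identifies $\cH^1$ with $V$. It identifies $\cH_+^1$ with the tangent space of the cone and $\cH^1_-$ with $P_\infty$. Let $x^0$ be the coordinate along $-z1$. By the dilaton equation,
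\[
x^0\,\A|_{\cH^1_+}=\exp\sum_g\hbar^{g-1}\F_g,
\]
up to a constant, and with the quadratic Taylor polynomial of $\F_0$ removed.

\begin{lemma}\label{lem:app}
Let $A=1+O(z)$ be a symplectic series that preserves total degree and is the identity on odd classes. Let $A_1$ be its restriction to $\cH^1$. Then
\[
x^0\,(\widehat A\A)|_{\cH_+^1}=\widehat A_1\big(x^0\A|_{\cH^1_+}\big).
\]
The right side is the Feynman rule for the polarization $A_1^{-1}P_\infty$.
\end{lemma}

\begin{proof}
Write $A=\re^{r}$. The coefficients of $r$ are nilpotent, so $\hat r$ commutes with the string operator $\widehat{1/z}$. It is therefore enough to prove the infinitesimal statement for any function $\A$ killed by $\widehat{1/z}$.

For $f\in\cH$, let $\hat f$ be the associated linear operator, normalized so that $[\hat r,\hat f]=\widehat{rf}$. Choose bases $e_\alpha$ of $\cH^2$ and $e^\alpha$ of $\cH^0$, compatible with $\cH_\pm$, such that $[\hat e^\alpha,\hat e_\beta]=\delta_{\alpha\beta}$. Exactly one $e^\alpha$ lies in $\cH_+$, namely a multiple $e^*$ of $1$. The dual vector $e_*$ is a multiple of $\pt/z$, and we scale it so that $\widehat{e_*/z}=x^0$. Put $f=re_*\in\cH^2_+$.

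A normally ordered term vanishes on $\cH_+^1$ if it contains multiplication by a coordinate of degree other than one. So on $\cH^1_+$ we have
\[
\hat r\A=\hat r_1\A+\hat f\,\hat e^*\A,\qquad\text{where } r_1=r|_{\cH^1}.
\]
Now set the odd coordinates, and those of degree at least three, equal to zero. The string equation becomes
\[
\sum_\alpha\widehat{e_\alpha/z}\;\hat e^\alpha\A=0 .
\]
Apply $\hat f$ and restrict to $\cH^1_+$. This gives
\[
x^0\,\hat f\,\hat e^*\A=\widehat{f/z}\,\A=[\hat r_1,x^0]\A .
\]
Hence $x^0\,\hat r\A=\hat r_1(x^0\A)$ on $\cH_+^1$, as required.
\end{proof}

\end{document}
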